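\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{problem}{Problem}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\YY}{\mathbf{Y}}
\newcommand{\Op}{\operatorname{Op}}

\begin{document}

\title{H\"older stability for a multi-frequency inverse source problem with
an arbitrarily small aperture in random inhomogeneous media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The multi-frequency inverse source problem for the 3-D Helmholtz equation is
considered when the field is measured only in one arbitrarily small ball. In
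a smooth medium this problem is severely ill-posed as soon as a ray misses
the ball. We prove that it is H\"older stable for almost every non-trapping
realization of a refractive index with decaying Gaussian fluctuations of any
finite smoothness $r>4$, however weak they are. The proof rests on a finite
time observability inequality for the wave equation, which needs no
geometric control condition and loses $r-1/2$ derivatives. This loss is
shown to be optimal. An increasing stability estimate and an algebraic
convergence rate of regularized solutions follow.
\end{abstract}

\section{Introduction and the problem statement}\label{sec1}

This paper concerns the recovery of an acoustic source in a known
inhomogeneous medium by a small array of receivers. Most rays leaving the
source never reach such an array, and the singularities they carry are
usually regarded as invisible. We show that a typical medium of finite
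smoothness returns all of them to the array as a faint echo, and that this
echo can be inverted stably.

Below $x\in\R^3$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. The refractive
index $\nn$ has the form
\begin{equation}\label{model}
\rho(x):=\nn^2(x)=\nn_0^2(x)\exp\big(\chi(x)X(x)\big),
\end{equation}
where:
\begin{enumerate}
\item The background $\nn_0\in C^\infty(\R^3)$ is positive and equals $1$
outside of a ball.
\item $X$ is a real centered stationary Gaussian field with an even spectral
density $S$, and for some $r>4$
\begin{equation}\label{spec}
\E X(x)X(y)=\int e^{i(x-y)\cdot\eta}S(\eta)\,d\eta,\qquad
S(\eta)\asymp\langle\eta\rangle^{-2r-3}.
\end{equation}
\item The envelope $\chi\in C^\infty(\R^3)$ is real. For some $\mu>3$ we
have $|\partial^\alpha\chi|\le C_\alpha\langle x\rangle^{-\mu}$ for all
$\alpha$, and $|\chi(x)|\ge c|x|^{-\mu}$ for large $|x|$.
\end{enumerate}
Condition \eqref{spec} covers the Mat\'ern (von K\'arm\'an) fields, whose
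realizations belong to $C^{r'}$ for all $r'<r$. The numbers $r$ and $\mu$
may be as large, and $\chi$ as small, as one wishes. The medium is
\emph{non-trapping} if no half-geodesic of the metric $\rho\,dx^2$ is
bounded. If $\nn_0$ is non-trapping and $\chi$ is replaced with
$\varepsilon\chi$, then the probability of this event tends to $1$ as
$\varepsilon\to0$.

Let $\Omega,\omega\subset\R^3$ be open balls, and let $f\in L^2(\Omega)$ be
real valued and extended by zero. Let $g$ be a known continuous function
without zeros on $(0,\infty)$. Denote by $u=u_f(x,k)$ the outgoing solution of
\begin{equation}\label{helm}
\Delta u+k^2\nn^2(x)u=g(k)f(x),\qquad x\in\R^3,\ k>0.
\end{equation}

\begin{problem}[Inverse source problem with a small aperture]\label{P1}
Given $\nn$ and $u(x,k)$ for $x\in\omega$, $k\in(\underline k,\overline k)$,
find $f$.
\end{problem}

The time dependent counterpart of \eqref{helm} is the model of
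thermoacoustic tomography,
\begin{equation}\label{wave}
\rho V_{tt}=\Delta V,\qquad \rho V(0,\cdot)=f,\qquad V_t(0,\cdot)=0 .
\end{equation}

\begin{problem}[Time dependent data]\label{P2}
Given $\nn$ and $V$ on $(0,T)\times\omega$, find $f$.
\end{problem}

Our starting point is the paper of Nguyen, Li and Klibanov \cite{NLK}. It
treats inhomogeneous media with data on a surface enclosing the source, and
proves a H\"older convergence rate for a truncated model. For such complete
data, stability and its improvement with growing $\overline k$ were studied
in \cite{BLT,CIL,EI} for homogeneous media and in \cite{ACTV,LZZ} for
inhomogeneous ones. Uniqueness holds without convexity assumptions
\cite{IL}. Increasing stability without such assumptions is suggested in
\cite{EI} on numerical grounds, and limited apertures and inhomogeneous
media are named as open directions in \cite{BLZ}.

For $C^\infty$ media there is a well known obstruction. Lipschitz stability
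holds when all singularities reach the receivers \cite{BLR,SU}. If some of
them do not, then there is no H\"older estimate in any Sobolev norms
\cite{Ng}, and the general estimates are logarithmic \cite{LL}. On the other
hand, random scattering enlarges the effective aperture of a time reversal
mirror. This was observed in \cite{DRF} and analyzed in \cite{BR,BPZ,FGS},
and we owe the physical idea of this paper to those works. They describe the
refocusing of a fixed source in a scaling limit. A stability estimate must
hold in one fixed medium for all sources at once, including those adapted
to that medium. We also mention that \cite{CHL,LPS} recover statistics of a
Gaussian potential of finite smoothness from one realization, and that weak
reflections from conormal singularities of a metric are studied in
\cite{HUV}.

Throughout the paper
\[
s=r-1/2 .
\]
We prove that almost surely, if the medium is non-trapping, then for
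\emph{all} balls $\Omega$ and $\omega$ there exist $T$ and $C$ such that
\begin{equation}\label{main}
\|f\|_{H^{-s}(\R^3)}\le C\|V\|_{L^2((0,T)\times\omega)}
\qquad\mbox{for all }f\in L^2(\Omega).
\end{equation}
If one geodesic through $\Omega$ misses $\overline\omega$, then $s$ cannot
be decreased. For Problem \ref{P1} with noise level $\delta$ and a source in
$H^\beta$, $0<\beta<r$, we obtain the error bound
$C(\delta^{\beta/(\beta+s)}+\overline k^{\,-\beta})$ in $L^2$. Thus a small
array attains the order of resolution of complete data, even for
discontinuous sources. The proof has four components:
\begin{enumerate}
\item A splitting of the medium, at each wave number, into a part that only
bends rays and an independent part that reflects them.
\item Time gating, after which the data are given to leading order by a
Gaussian matrix. It describes the echo from a distant spherical layer.
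\item Variance estimates showing that this matrix acts as a tall one when
the layer is thick.
\item The intrinsic freeness theorem of Bandeira, Boedihardjo and van Handel
\cite{BBH}. Its leading term contains no logarithm of the dimension, which
is why $T$ does not depend on the frequency.
\end{enumerate}

\begin{remark}
By the finite speed of propagation, \eqref{main} for given $\Omega,\omega$
remains true if $\chi$ is cut off outside of a sufficiently large ball. The
medium is then homogeneous outside of a bounded set, as in \cite{NLK}. We do
not treat trapping media, nor arbitrarily small $\omega$ for one fixed
compactly supported $\chi$. The constant in \eqref{main} depends on the
realization, and we do not estimate it.
\end{remark}

Section \ref{sec2} isolates the echo. Section \ref{sec3} contains the
deterministic tools, and Section \ref{sec4} the main estimate. Stability and
convergence are proven in Section \ref{sec5}, and the optimality of $s$ in
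Section \ref{sec6}.

\section{Reduction to a Gaussian matrix}\label{sec2}

Until Section \ref{sec6} we enlarge $\Omega$ and shrink $\omega$ so that
$\Omega$ is centered at $0$ and has an integer radius, and
$\omega\subset\Omega$ has a rational center and a rational radius $\ell\le1$.
Let $\Omega'$ be the concentric ball whose radius exceeds that of $\Omega$
by $1$. A norm without a subscript is an $L^2$ norm or an operator norm.

\subsection{Truncation of the spectrum of the medium}

Let $K$ run over the sequence $K_j=j^{4/3}$, and put $h=1/K$. Using the
spectral representation of $X$, write $X=X^\flat+X^\sharp$, where $X^\flat$
contains the frequencies $|\eta|\le K^{3/4}$ and $X^\sharp$ the remaining
ones. These two fields are independent. Put
$\rho_K=\nn_0^2\exp(\chi X^\flat)$, and let $\E^\sharp$ be the expectation
conditioned on $X^\flat$.

\begin{lemma}\label{paths}
Almost surely, for every $r'<r$ we have $\rho\in C_b^{r'}(\R^3)$,
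$\rho_K\to\rho$ in $C_b^4(\R^3)$, and
\begin{gather}
|\partial^\alpha(\rho-1)|\le C\langle x\rangle^{-3}\quad(|\alpha|\le2),
\label{decay}\\
\|\partial^\alpha\rho_K\|_\infty\le C_\alpha K^{\frac34(|\alpha|-4)_+}
\quad(\mbox{all }\alpha),\qquad
\|\chi X^\sharp\|_\infty\le CK^{-3r'/4}.\label{symb}
\end{gather}
\end{lemma}

\begin{proof}
Let $\widetilde X$ be a centered stationary Gaussian field with spectral
density $\widetilde S$. For $\beta\ge0$, $\epsilon>0$ and large $p$, the
Sobolev embedding on unit cubes gives
\[
\E\sup_x\langle x\rangle^{-\epsilon p}
\|\widetilde X\|^p_{C^\beta(B(x,1))}
\le C\Big(\int\langle\eta\rangle^{2\beta+2\epsilon}\widetilde S\,d\eta
\Big)^{p/2}.
\]
Apply this to $X$, $X^\flat$ and $X^\sharp$. The Markov inequality and the
Borel--Cantelli lemma turn the moment bounds into almost sure bounds at the
cost of a factor $K^\epsilon$. The losses are absorbed, since $r>4$, $r>r'$
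and $\mu>3$.
\end{proof}

We consider only realizations with these properties. Let
$W=(-\rho^{-1}\Delta)^{1/2}$, a self-adjoint operator in $L^2(\rho\,dx)$, and
let $\|\varphi\|_\beta=\|\langle W\rangle^\beta\varphi\|_{L^2(\rho\,dx)}$.
Then $V=\cos(tW)\rho^{-1}f$ and
\begin{equation}\label{norms}
\|\rho^{-1}f\|_\beta\asymp\|f\|_{H^\beta},\qquad|\beta|<r.
\end{equation}
Indeed, $\rho^{\pm1}$ are multipliers of these Sobolev spaces, so
\eqref{norms} follows from elliptic regularity, interpolation and duality.

\subsection{The echo}

Fix a real even $\phi\in C_0^\infty(-1,1)$ with $\hat\phi\ge0$,
$\hat\phi(0)=1$ and $\hat\phi>0$ on $[-2,2]$. Let $M$ be the convolution in
$t$ with $\Lambda\phi(\Lambda t)e^{-iKt}$. It is self-adjoint, and
\[
Me^{-ikt}=m(k)e^{-ikt},\qquad m(k)=\hat\phi\big((k-K)/\Lambda\big).
\]
We take $\Lambda=K^{1/4}$, except in Section \ref{sec6}, where
$\Lambda=K^{3/4}$. Define
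\begin{equation}\label{ret}
\cE F(t)=\int_{-\infty}^t\cos\big((t-t')W\big)\rho^{-1}F(t')\,dt'.
\end{equation}
Thus $\cE F=U_t$, where $U$ is the retarded solution of
$\rho U_{tt}-\Delta U=F$. Let $\cE_K$ be the same operator for
$P_K=\rho_K\partial_t^2-\Delta$. Its adjoint $\cE_K^*$ in $L^2(dt\,dx)$ is
obtained by reversing time.

Let $I$ be a bounded interval. For complex valued $f\in L^2(\Omega')$ and
$\psi\in L^2(I\times\omega)$ put
\begin{gather*}
A_Kf=M^2\cE(\delta\otimes f)\big|_{I\times\omega},\qquad
v_f=M\cE_K(\delta\otimes f),\qquad w_\psi=M\cE_K^*\psi,\\
B_{f,\psi}(x)=\int\partial_tv_f(t,x)\,\overline{w_\psi(t,x)}\,dt .
\end{gather*}
The last integrand is supported in a fixed compact set. Define the operator
$Y_K$ by
\begin{equation}\label{Y}
\langle Y_Kf,\psi\rangle=-\int\rho_K\chi X^\sharp B_{f,\psi}\,dx .
\end{equation}
With $q=\rho-\rho_K=\rho_K\chi X^\sharp+O(\|\chi X^\sharp\|_\infty^2)$ we
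have $\cE=\cE_K-\cE q\partial_t\cE_K$, and hence
\[
\cE=\cE_K-\cE_Kq\partial_t\cE_K+\cE(q\partial_t\cE_K)^2 .
\]
Each $\partial_t$ can be moved to $M$, where it costs a factor $CK$. By
\eqref{symb}, $K\|q\|_\infty=o(1)$ and
$K^2\|\chi X^\sharp\|_\infty^2=o(K^{-s})$. Therefore, uniformly for
$\|f\|\le1$,
\begin{align}
A_Kf&=Mv_f\big|_{I\times\omega}+Y_Kf+o(K^{-s}),\label{born}\\
Mv_f(t)&=\tfrac12e^{-itW}m(W)^2\rho^{-1}f+o(1)
\quad\mbox{in }L^2(\R^3),\label{free}
\end{align}
where \eqref{free} holds locally uniformly in $t\ge1$.

We now pass to finite dimensions. Integration by parts in \eqref{ret} gives,
on bounded time intervals,
\[
\|\partial_t^jv_f(t)\|\le CK^{j+3}\|f\|_{H^{-1}(\R^3)},\qquad
\|\partial_t^jw_\psi(t)\|\le CK^{j+3}\|\psi\|_{H^{-1}(\R^4)}.
\]
Let $\Pi$ and $\Pi'$ be the orthogonal projections of $L^2(\Omega')$ and
$L^2(I\times\omega)$ onto the functions which are constant on the cells of a
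cubic grid of mesh $K^{-r-20}$. Their ranks are bounded by a power of $K$.
By the Poincar\'e inequality, $1-\Pi$ and $1-\Pi'$ have norms
$O(K^{-r-20})$ from $L^2$ to $H^{-1}$. Consequently
\begin{equation}\label{compress}
\YY:=\Pi'Y_K\Pi=Y_K+o(K^{-s}),\qquad
B_{\Pi f,\Pi'\psi}(x)=B_{f,\psi}(x)+o(1)\|f\|\|\psi\|.
\end{equation}
The second relation is uniform on compact sets disjoint from
$\overline{\Omega'}$. It uses the interior elliptic estimate for
$\Delta u=\rho_Ku_{tt}$ and the embedding $H^2\subset L^\infty$. Conditioned
on $X^\flat$, the operator $\YY$ is a centered Gaussian matrix.

\section{Waves in the truncated medium}\label{sec3}

In this section the realization is fixed. Geodesics are those of
$\rho\,dx^2$ and have unit speed. We write $\gamma_{x,\theta}$ for the one
starting at $x$ in the direction $\theta\in\mathbb S^2$.

\subsection{Geodesics}

\begin{lemma}\label{geo}
Let the medium be non-trapping. There are constants $C_0,c_0>0$, independent
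of $\omega$, such that every geodesic with $\gamma(0)\in\overline{\Omega'}$
satisfies
\begin{equation}\label{escape}
\big||\gamma(t)|-|t|\big|\le C_0\quad(t\in\R),\qquad
\dot\gamma(t)=\pm\frac{\gamma(t)}{|\gamma(t)|}+O(|t|^{-1})
\quad(t\to\pm\infty),
\end{equation}
uniformly in $\gamma$. Every geodesic spends a time at most $C_0\ell$ in
$\overline\omega$. For all large $|x|$,
\begin{equation}\label{solid}
\big|\{\theta:\gamma_{x,\theta}\mbox{ meets }\overline{\Omega'}\}\big|
\le\frac{C_0}{|x|^2},\qquad
\int_{\mathbb S^2}\int_0^\infty1_\omega(\gamma_{x,\theta}(t))\,dt\,d\theta
\ge\frac{c_0\ell^3}{|x|^2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{decay}, $(|\gamma|^2)''\ge1$ outside of a large ball. Non-trapping
and compactness then give $|\gamma(t)|\ge c|t|-C$ uniformly. Hence
$|\ddot\gamma|\le C\langle t\rangle^{-3}$, and two integrations give
\eqref{escape}. In particular, $\gamma$ visits $\overline{\Omega'}$ only
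within a bounded time interval. As $\ddot\gamma$ is bounded and
$|\dot\gamma|\ge c$, the time spent in $\overline\omega$ is $O(\ell)$. The
first inequality in \eqref{solid} also follows from \eqref{escape}.

The curvature along $\gamma$ is $O(\langle t\rangle^{-3})$. By the Gronwall
inequality, Jacobi fields with $J(0)=0$, $|J'(0)|=1$ satisfy
$|J(t)|\le C|t|$. The determinant of the normal Jacobi matrix does not change
when a geodesic segment is reversed. So the Jacobian of
$(t,\theta)\mapsto\gamma_{x,\theta}(t)$ is at most $C|x|^2$ on the preimage
of $\omega$. This map is onto, and the area formula completes the proof.
\end{proof}

\subsection{Propagation along rays}

We call a family \emph{negligible} if it is $O(K^{-N})$ for every $N$. We
use the semiclassical wave front set $\mathrm{WF}$ in $\R^4$, including its
part at fiber infinity \cite[Appendix E]{DZ}. A \emph{ray} is a curve
$(t,x,\tau,\xi)=(t,\gamma(t),-1,\rho\dot\gamma(t))$, where $\gamma$ is a
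geodesic. A family $u_K$ is \emph{tuned} in a normed space if it is bounded
and $(h\partial_t+i)^ju_K\to0$ for all $j\ge1$. The kernel of
$(h\partial_t+i)^jM$ has $L^1$ norm $O(h^{j/4})$, so $M$ turns bounded
families into tuned ones.

\begin{lemma}\label{prop}
\emph{(a)} Let $f_K$ and $\psi_K$ be bounded in $L^2$. Then
$\mathrm{WF}(v_{f_K})$ is contained in the union of
$\mathrm{WF}(M(\delta\otimes f_K))$ and the forward rays issuing from it.
Likewise, $\mathrm{WF}(w_{\psi_K})$ is contained in the union of
$\mathrm{WF}(M\psi_K)$ and the backward rays issuing from it.

\emph{(b)} Let $P_Ku_K=0$ for $t$ in an open interval $J$, and let $u_K$ be
tuned in $L^\infty(J;L^2)$. Along a subsequence, there is a measure $\nu$ on
the set of geodesics such that, for every $t\in J$,
\[
\rho|u_K(t)|^2dx\to\int\delta_{\gamma(t)}\,d\nu(\gamma)\quad\mbox{vaguely}.
\]
The measure $\nu$ is carried by the rays contained in $\mathrm{WF}(u_K)$.
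\end{lemma}

\begin{proof}
For a fixed smooth coefficient these facts are standard. We check that the
proofs apply to $\rho_K$. Let $\mathcal S$ be the class of symbols which
lose $h^{-3/4}$ under each derivative in $(t,x)$ and nothing under
derivatives in $(\tau,\xi)$. A dilation turns it into the class $S_{3/8}$ of
\cite[Chapter 4]{Zw}. So its operators are bounded in $L^2$, and successive
terms of the composition formula gain $h^{1/4}$. By \eqref{symb}, $\rho_K$
and its first two derivatives belong to $\mathcal S$. The symbol of $h^2P_K$
is $p_K=|\xi|^2-\rho_K\tau^2$, and it converges locally in $C^4$ to
$p=|\xi|^2-\rho\tau^2$. Thus there is an elliptic parametrix off $\{p=0\}$,
and for each fixed $a\in C_0^\infty(T^*\R^4)$
\begin{equation}\label{comm}
\tfrac ih[h^2P_K,\Op(a)]=\Op(\{p_K,a\})+h\Op(e)+O(h^\infty),
\end{equation}
where $e\in\mathcal S$ is supported in $\operatorname{supp}a$.

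(a) Let $u=v_{f_K}$. By ellipticity and the bound
$(h\partial_t+i)^ju=O(h^{j/4})$, the set $\mathrm{WF}(u)$ lies in
$\{p=0,\tau=-1\}$ away from the wave front set of the source. Also, $u=0$
for $t<-1$. Take a segment of a ray which starts at a time $t<-2$ and avoids
the wave front set of the source. In $C^1$ coordinates $(y_1,y')$ around it,
the Hamilton field of $p$ is $\partial_{y_1}$ and the segment lies in
$\{y'=0\}$. Let $\Phi$ be a smooth function which is close in $C^1$ to
$y_1+|y'|^2/\epsilon$, with $\epsilon$ small. Then $\{p_K,\Phi\}\ge1/2$ for
large $K$. Put
\[
a=\zeta(t)e^{-1/(c-\Phi)}1_{\Phi<c},\qquad
b=a\sqrt{2\{p_K,\Phi\}}/(c-\Phi)\in\mathcal S,
\]
where $\zeta$ rises from $0$ to $1$ on $(-2,-3/2)$. Then
$\{p_K,a^2\}=-b^2$ for $t>-3/2$. If $u=O(h^N)$ microlocally near
$\operatorname{supp}a$, then \eqref{comm} for $a^2$ gives
$\Op(b)u=O(h^{N+1/8})$. Induction, with $c$ decreasing slightly at each
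step, shows that the segment misses $\mathrm{WF}(u)$. For $w_{\psi_K}$
reverse time.

(b) By the equation, $h^2\partial^2u_K$ is bounded in $L^\infty(J;L^2)$.
Hence a semiclassical measure of $u_K$ projects onto the limit of
$|u_K|^2dt\,dx$. It is supported in $\{p=0,\tau=-1\}$, and by \eqref{comm} it
is invariant under the Hamilton flow of $p$. Along this flow $\dot t=2\rho$.
So $\rho$ times this measure has the form $dt\otimes d\nu(\gamma)$.
Convergence for each fixed $t$ follows from equicontinuity, since
\[
\partial_t\operatorname{Im}(\rho_K\overline u_K\,h\partial_tu_K)
=\operatorname{div}\operatorname{Im}(\overline u_K\,h\nabla u_K),\qquad
h\partial_tu_K=-iu_K+o(1).\qedhere
\]
\end{proof}

Since this lemma and the next one apply to arbitrary sequences, the
estimates derived from them are uniform over unit balls of data.

\subsection{Point sources}

For a large integer $R$ put
\begin{equation}\label{layer}
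I=(4R,6R),\qquad\Sigma=\{1.5R\le|x|\le3.5R\},\qquad
\Sigma_0=\{2.4R\le|x|\le2.6R\}.
\end{equation}
For $z\in C_0^\infty(\R)$ let $Z_x[z]=h\cE_K(z\otimes\delta_x)$ and
$Z_x^*[z]=h\cE_K^*(z\otimes\delta_x)$.

\begin{lemma}\label{point}
\emph{(a)} If $x$ and $\operatorname{supp}z$ stay in bounded sets, then
$\sup_t\|Z_x[z](t)\|\le C(\|z\|+\|hz'\|)$.

\emph{(b)} Let the medium be non-trapping and $R\ge R_0$. Let
$x=x_K\in\Sigma$, and let $z=z_K$ be tuned in $L^2(\R)$ and supported where
$|t-|x||\le C_0+2$. Then
\begin{align}
\|Z^*_x[z](0)\|^2_{L^2(\Omega')}&\le CR^{-2}\|z\|^2+o(1),\label{up}\\
\|Z_x[z]\|^2_{L^2(I\times\omega)}&\ge c\ell^3R^{-2}\|z\|^2-o(1)
\qquad\mbox{if }x\in\Sigma_0.\label{low}
\end{align}
The constants $R_0,C,c$ do not depend on $\omega$ and $R$.
\end{lemma}

\begin{proof}
We use the first term of Hadamard's expansion for the metric $\rho_Kdx^2$.
In a normal neighborhood of $x$, let $d(y)$ be the distance from $x$ and let
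$\Theta(y)$ be the volume density in normal coordinates. Put
\[
b(y)=\frac{(\rho_K(x)\rho_K(y))^{1/4}}{4\pi d(y)\,\Theta(y)^{1/2}} .
\]
Then $|\nabla d|^2=\rho_K$ and $\operatorname{div}(b^2\nabla d)=0$ for
$y\ne x$. The metrics are bounded in $C^4$, so $\Theta$ is bounded in $C^2$
and $\nabla\Theta=O(d)$. If $\Delta_K$ is the Laplace--Beltrami operator,
then $\Delta(\rho_K^{1/4}w)=\rho_K^{5/4}\Delta_Kw+w\Delta\rho_K^{1/4}$. It
follows that $\Delta b=O(1/d)$ for $y\ne x$, and
\[
P_K\big(b\,z(t-d)\big)=z\otimes\delta_x-(\Delta b)\,z(t-d).
\]
The last term is $O(\|z\|)$ in $L^2(dy)$ for each $t$. The energy estimate
gives
\begin{equation}\label{had}
Z_x[z]=b\,hz'(t-d)+O(h\|z\|)\quad\mbox{in }L^2(dy),
\end{equation}
as long as the wave stays in the normal neighborhood. To prove (a), split
$z$ into finitely many short pulses. Use the above representation until each
pulse has left $x$, and the conservation of energy afterwards.

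In (b) we may assume that $x_K\to x$ and that $|z_K|^2dt$ converges to a
measure $\lambda$. For large $R$, \eqref{decay} shows that the normal
neighborhood contains the geodesic ball of radius $2C_0+10$. Hence
\eqref{had} is still valid after the source has stopped. From that time on,
$Z_x[z]$ is a homogeneous solution, and it is tuned by (a). In geodesic polar
coordinates $\rho_Kb^2dy=(4\pi)^{-2}\rho_K(x)^{1/2}\,\mathrm dd\,\mathrm d\theta$.
Moreover, $(h\nabla+\nabla d\,h\partial_t)\big(b\,hz'(t-d)\big)=O(h)$ away
from $x$, so the limit measure is carried by outgoing radial rays. Thus the
measure $\nu$ of Lemma \ref{prop} is the image of
$(4\pi)^{-2}\nn(x)\,d\lambda(t_0)\,d\theta$ under
$(t_0,\theta)\mapsto\gamma_{x,\theta}(\cdot-t_0)$. If $x\in\Sigma_0$, then by
\eqref{escape} these geodesics can reach $\omega$ after $t_0$ only at times
in $I$. So \eqref{low} follows from the second inequality in \eqref{solid}.
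After the reversal of time, \eqref{up} follows from the first one.
\end{proof}

\subsection{A Hilbert--Schmidt bound}

Let $L_K=\Delta+K^2\rho_K$. Denote by $\mathcal Q$ the space $H^2(\R^3)$ with
the norm $\|u\|_{\mathcal Q}^2=\|u\|^2+K^{-5/2}\|L_Ku\|^2$. Note that
$\|h\nabla u\|\le C\|u\|_{\mathcal Q}$.

\begin{lemma}\label{HS}
Fix $\zeta\in C_0^\infty(\R^3)$. Let $e\in L^2(\R^3)$ with $\hat e(\eta)=0$
for $|\eta|<K$, and let $a=\zeta\rho_Ke$. Then the Hilbert--Schmidt norm of
the form $\int au\overline w\,dx$ on $\mathcal Q\times\mathcal Q$ is at most
$CK^{7/8}\|e\|$.
\end{lemma}

\begin{proof}
Cover $\operatorname{supp}\zeta$ by cubes $Q$ with side $h^{1/2}$, centers
$x_Q$ and bounded overlap. Take real cutoffs $\chi_Q\in C_0^\infty(Q)$ at
this scale with $\sum\chi_Q^3=1$ on $\operatorname{supp}\zeta$.

We first show that $u$ cannot concentrate on one cube. For
$\varrho=(h+|x-x_Q|^2)^{1/2}$, the Morawetz identity reads
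\[
-\operatorname{Re}\int L_Ku\,(2\nabla\varrho\cdot\nabla\overline u
+\overline u\Delta\varrho)
=\int2\nabla^2\varrho(\nabla u,\nabla\overline u)
+\big(K^2\nabla\varrho\cdot\nabla\rho_K-\tfrac12\Delta^2\varrho\big)|u|^2 .
\]
Here $\nabla^2\varrho\ge0$ everywhere, $\nabla^2\varrho\ge cK^{1/2}$ on
$2Q$, and $|\Delta^2\varrho|\le CK^{3/2}$. The left hand side is at most
$CK^{9/4}\|u\|^2_{\mathcal Q}$. Hence
$\|h\nabla u\|^2_{L^2(2Q)}\le CK^{-1/4}\|u\|_{\mathcal Q}^2$. Testing $L_Ku$
against $\overline u$ times a cutoff gives the same bound for
$\|u\|_{L^2(Q)}^2$.

Let $G_Q$ be the Fourier multiplier with the radial symbol
\[
G_Q(\xi)=\big(1+K^{-3}(|\xi|^2-K^2\rho_K(x_Q))^2\big)^{-1/2},
\]
and let $T_Qu=G_Q^{-1}(\chi_Qu)$. Freezing the coefficient, we obtain
\[
\|T_Qu\|^2\le C\int_Q\big(|u|^2+|h\nabla u|^2+K^{-3}|L_Ku|^2\big).
\]
Therefore $\|T_Q\|^2_{\mathcal Q\to L^2}\le CK^{-1/4}$ and
$\sum_Q\|T_Qw\|^2\le C\|w\|^2_{\mathcal Q}$. Our form is that of the operator
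$\sum_QT_Q^*N_QT_Q$, where $N_Q=G_Q\,\chi_Qa\,G_Q$. Its squared
Hilbert--Schmidt norm is thus at most
\[
CK^{-1/4}\sum_Q\|N_Q\|_{HS}^2
=CK^{-1/4}\sum_Q\int|\widehat{\chi_Qa}(\eta)|^2(G_Q^2*G_Q^2)(\eta)\,d\eta .
\]
The formula for the convolution of radial functions in $\R^3$ gives
\[
(G_Q^2*G_Q^2)(\eta)\le\frac{2\pi}{|\eta|}
\Big(\int_0^\infty G_Q^2(t)\,t\,dt\Big)^2\le\frac{CK^3}{|\eta|}.
\]
By \eqref{symb}, $\widehat{\chi_Qa}$ is negligible relative to $\|e\|$ for
$|\eta|\le K/2$. The total is at most $CK^{7/4}\|e\|^2$.
\end{proof}

\section{A lower bound for the echo}\label{sec4}

Let $Y=\sum\mathfrak g_iY_i$ be a complex $d_2\times d_1$ matrix, where
$\mathfrak g_i$ are independent standard real Gaussian variables. Put
\[
\sigma_1^2=\|\E Y^*Y\|,\quad\sigma_2^2=\|\E YY^*\|,\quad
\sigma=\max(\sigma_1,\sigma_2),\quad\mathsf v^2=\|\operatorname{Cov}(Y)\|,
\]
where $\operatorname{Cov}(Y)$ is the covariance matrix of the entries. For
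$t\ge0$ let
\[
\epsilon(Y,t)=(\mathsf v\sigma)^{1/2}\log^{3/4}(d_1+d_2)+\mathsf vt .
\]
Let $c_i$ be the creation operators on the full Fock space, so that
$c_i^*c_j=\delta_{ij}$, and let
$Y_{\rm free}=\sum Y_i\otimes(c_i+c_i^*)$. Theorem 2.1 of \cite{BBH} implies
the following. \emph{If $Y_0$ and all $Y_i$ are self-adjoint, then with
probability at least $1-e^{-t^2}$ the spectrum of $Y_0+Y$ lies within the
distance $C\epsilon(Y,t)$ from the spectrum of
$Y_0\otimes1+Y_{\rm free}$.} The constant $C$ is universal. We need a
consequence for rectangular matrices.

\begin{lemma}\label{rm}
With probability at least $1-e^{-t^2}$,
\begin{equation}\label{rmeq}
Y^*Y\ge\tfrac12\E Y^*Y-\sigma_2^2-C\sigma\epsilon(Y,t).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\sigma>0$. Write $Y_{\rm free}=L+L'$ with
$L=\sum Y_i\otimes c_i$. Then $L^*L=\E Y^*Y\otimes1$ and
$L'L'^*=\E YY^*\otimes1$. Hence
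$Y_{\rm free}^*Y_{\rm free}\ge\frac12\E Y^*Y\otimes1-\sigma_2^2$. Put
\[
D=\big(\sigma^2-\tfrac12\E Y^*Y\big)^{1/2},\qquad
G=\begin{pmatrix}Y\\D\end{pmatrix},\qquad
\mathcal X=\begin{pmatrix}\sigma&G^*\\G&-\sigma\end{pmatrix}.
\]
By the Schur complement formula, the positive spectrum of $\mathcal X$ is
the spectrum of $(\sigma^2+G^*G)^{1/2}$. The rest of the spectrum lies in
$(-\infty,-\sigma]$. The same is true for the free model, whose positive
spectrum is therefore at least $(2\sigma^2-\sigma_2^2)^{1/2}$. Since
$\epsilon(\mathcal X-\E\mathcal X,t)\le C\epsilon(Y,t)$, the theorem just
quoted shows that either $\sigma\le C\epsilon(Y,t)$ or
\[
\sigma^2+G^*G\ge2\sigma^2-\sigma_2^2-C\sigma\epsilon(Y,t).
\]
Each alternative implies \eqref{rmeq}.
\end{proof}

\begin{theorem}[Estimate in one frequency band]\label{band}
Almost surely the following holds. If the medium is non-trapping, then for
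each $\Omega$ there exist $R_0,c_1,C_1>0$ such that for every $\omega$, every
integer $R\ge R_0$, $I=(4R,6R)$ and all sufficiently large $K$,
\begin{equation}\label{bandeq}
\|A_Kf\|^2\ge K^{-2s}R^{-2\mu-2}\ell
\Big(c_1\ell^2R\,\|m(W)^2\rho^{-1}f\|^2-C_1\|f\|^2\Big),
\qquad f\in L^2(\Omega').
\end{equation}
\end{theorem}

\begin{proof}
Apply Lemma \ref{rm} to $\YY$, conditionally on $X^\flat$, with $t=\log K$.
There are countably many triples $(\Omega,\omega,R)$. By the Borel--Cantelli
lemma, almost surely \eqref{rmeq} holds for each triple and all large $K$,
with $\E^\sharp$ in place of $\E$. Fix a non-trapping realization with this
property. The quantities on the right of \eqref{rmeq} depend only on
$\rho_K$, so the rest of the proof is deterministic.

Below $\|f\|,\|\psi\|\le1$. The constants $c,C$ do not depend on $\omega$
and $R$, whereas the symbols $O$ and $o$ refer to $K\to\infty$ for fixed
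$\omega$ and $R$.

\vspace{4pt}\noindent
\textbf{Step 1}. Localization of the echo. By Lemmas \ref{geo} and
\ref{prop}, the functions $v_f$ and $w_\psi$ are locally negligible, with
all derivatives, outside of the sets
\[
\{t\ge0,\ |t-|x||\le C_0\}\quad\mbox{and}\quad
\{4R-C_0\le t+|x|\le6R+C_0\},
\]
respectively. In particular, $Mv_f$ is negligible on $I\times\omega$. By
\eqref{born} and \eqref{compress},
\begin{equation}\label{AY}
A_K=\YY+o(K^{-s}).
\end{equation}
The two sets meet only where $2R-C_0\le|x|\le3R+C_0$. Hence $B_{f,\psi}$ is
negligible in $L^2(\R^3\setminus\Sigma)$. For $x\in\Sigma$ its defining
integral can be restricted to $J_x=\{t:|t-|x||\le C_0+1\}$ with a negligible
error.

Over the intersection of the two sets, \eqref{escape} gives
$|\xi-x/|x||\le C/R$ on $\mathrm{WF}(v_f)$ and $|\xi+x/|x||\le C/R$ on
$\mathrm{WF}(w_\psi)$. So the local frequencies of
$\partial_tv_f\overline{w_\psi}$ are close to $2Kx/|x|$. A partition of unity
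and \eqref{symb} show that
\begin{equation}\label{annulus}
\widehat{\rho_K\chi B_{f,\psi}}\mbox{ is negligible in $L^2$ outside of }
\{K\le|\eta|\le3K\}.
\end{equation}

\vspace{4pt}\noindent
\textbf{Step 2}. Formulas for the variances. By \eqref{Y},
\begin{equation}\label{var}
\E^\sharp|\langle Y_Kf,\psi\rangle|^2
=\int_{|\eta|>K^{3/4}}S(\eta)\,|\widehat{\rho_K\chi B_{f,\psi}}(\eta)|^2d\eta .
\end{equation}
By Step 1 and \eqref{spec}, this is comparable with
$K^{-2r-3}R^{-2\mu}\|B_{f,\psi}\|^2_{L^2(\Sigma)}$, up to a negligible term.
We sum over an orthonormal basis of the range of $\Pi'$ or of $\Pi$. The
errors remain negligible, because the ranks grow polynomially. Using
\eqref{compress} and $2s=2r-1$, we obtain
\begin{align}
K^{2s}R^{2\mu}\,\E^\sharp\|\YY f\|^2&\asymp
\int_\Sigma\sup_\psi|h^2B_{f,\psi}(x)|^2dx,\label{v1}\\
K^{2s}R^{2\mu}\,\E^\sharp\|\YY^*\psi\|^2&\asymp
\int_\Sigma\sup_f|h^2B_{f,\psi}(x)|^2dx,\label{v2}
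\end{align}
where each inequality holds up to an additive $o(1)$. Put
$z_x=1_{J_x}h\partial_tv_f(\cdot,x)$ and
$\tilde z_x=1_{J_x}w_\psi(\cdot,x)$. By duality, up to negligible terms,
\begin{equation}\label{recip}
h^2B_{f,\psi}(x)=\langle Z_x[Mz_x],\psi\rangle
=-\langle f,Z_x^*[h\partial_tM\tilde z_x](0)\rangle,\qquad x\in\Sigma .
\end{equation}

\vspace{4pt}\noindent
\textbf{Step 3}. Estimate of $\E^\sharp\YY^*\YY$. Since
$\int_\Sigma\|z_x\|^2dx=O(1)$, Lemma \ref{point}(a), \eqref{v1} and
\eqref{recip} give $\sigma_1=O(K^{-s})$. By \eqref{low}, the right hand side
of \eqref{v1} is at least
\[
c\ell^3R^{-2}\int_{\Sigma_0}\|Mz_x\|^2dx-o(1)\ge
c\ell^3R^{-2}\int_{2.45R}^{2.55R}\|Mv_f(t)\|^2_{L^2(\Sigma_0)}dt-o(1).
\]
For these $t$ the function $Mv_f(t)$ is negligible outside of $\Sigma_0$.
Hence, by \eqref{free},
\begin{equation}\label{s1}
K^{2s}R^{2\mu}\,\E^\sharp\|\YY f\|^2\ge
c\ell^3R^{-1}\|m(W)^2\rho^{-1}f\|^2-o(1).
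\end{equation}

\vspace{4pt}\noindent
\textbf{Step 4}. Estimate of $\sigma_2$. For $\varphi\in L^2(\R^3)$ we have
$\langle w_\psi(0),\varphi\rangle
=\langle\psi,M\cE_K(\delta\otimes\varphi)\rangle$. Apply Lemma
\ref{prop}(b) to $M\cE_K(\delta\otimes\varphi)$ for $t>1$. Since a geodesic
spends a time at most $C_0\ell$ in $\overline\omega$, we get
$\|w_\psi(0)\|^2\le C\ell+o(1)$.

Now apply Lemma \ref{prop}(b) to $w_\psi$ for $t<4R-1$. Its measure $\nu$ has
mass at most $C\ell$. It is carried by geodesics with
$\gamma(t_0)\in\overline\omega$ for some $t_0\in\overline I$. On such a
geodesic, \eqref{escape} shows that $t\in J_{\gamma(t)}$ only if
$|2t-t_0|\le2C_0+1$. Consequently
\[
\int_\Sigma\|\tilde z_x\|^2dx\le C\ell+o(1).
\]
Together with \eqref{up}, \eqref{v2} and \eqref{recip}, this gives
\begin{equation}\label{s2}
K^{2s}R^{2\mu}\sigma_2^2\le C\ell R^{-2}+o(1).
\end{equation}
The factor $R$ by which \eqref{s1} exceeds \eqref{s2} has a simple origin. An
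outgoing pulse is reflected throughout the layer, while a returning ray
crosses that pulse only once.

\vspace{4pt}\noindent
\textbf{Step 5}. Estimate of $\mathsf v$. Let $\YY[e]$ be the matrix obtained
by replacing $X^\sharp$ with a function $e$ in \eqref{Y}. By \eqref{var} and
duality, $\mathsf v=\sup\|\YY[e]\|_{HS}$, where
\[
e(x)=\int_{|\eta|>K^{3/4}}e^{ix\cdot\eta}S(\eta)^{1/2}e_0(\eta)\,d\eta,
\qquad\|e_0\|\le1 .
\]
By \eqref{annulus}, we may restrict this integral to $K\le|\eta|\le3K$ with a
negligible error. Then $\|e\|=O(K^{-r-3/2})$. By Step 1, we may also multiply
$\chi$ by a fixed cutoff equal to $1$ on $\Sigma$, and restrict the time
integral in $B_{f,\psi}$ to $1<t<4R-1$.

For these $t$ both $v_f$ and $w_\psi$ solve $P_Ku=0$, so that
$L_Ku=\rho_K(\partial_t^2+K^2)u$. The kernel of $(\partial_t^2+K^2)M$ has
$L^1$ norm $O(K\Lambda)=O(K^{5/4})$. Hence the maps
$f\mapsto h\partial_tv_f(t)$ and $\psi\mapsto w_\psi(t)$ are uniformly
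bounded into $\mathcal Q$. Lemma \ref{HS} and integration in $t$ give
\[
\mathsf v=O(K\cdot K^{7/8}\cdot K^{-r-3/2})=O(K^{-s-1/8}).
\]

\vspace{4pt}\noindent
\textbf{Step 6}. By Steps 3--5,
$\sigma\epsilon(\YY,\log K)=o(K^{-2s})$. We substitute \eqref{s1} and
\eqref{s2} in \eqref{rmeq}. By \eqref{AY},
$\|A_Kf\|^2\ge\frac12\|\YY f\|^2-o(K^{-2s})$. For large $K$ all remainders are
absorbed in the term with $C_1$, and \eqref{bandeq} follows.
\end{proof}

\section{Stability and convergence analysis}\label{sec5}

We use Tataru's unique continuation theorem \cite{Ta}: if $\rho\in C^1$ is
independent of $t$ and an $H^1_{\rm loc}$ solution of $\rho V_{tt}=\Delta V$
vanishes on $(-T,T)\times\omega$, then it vanishes where
$|t|+\operatorname{dist}(x,\omega)<T$. The distance is that of
$\rho\,dx^2$. After mollification in $t$, this applies to
$\cos(tW)\varphi$ whenever $\|\varphi\|_{-s}<\infty$.

\subsection{Observability from an arbitrary ball}

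\begin{theorem}[Stability for Problem \ref{P2}]\label{obs}
Almost surely the following holds. If the medium \eqref{model} is
non-trapping, then for all balls $\Omega,\omega$ there exist $T,C>0$ such
that \eqref{main} is valid. If $\omega\subset\Omega$ has radius $\ell\le1$,
then one can take $T\le C'\ell^{-2}$, where $C'$ depends only on the medium
and on $\Omega$.
\end{theorem}

\begin{proof}
Let $\varphi=\rho^{-1}f$. Write $M_j,m_j$ for $M,m$ at $K=K_j$, and let
$\overline M_j$ be the convolution with the conjugate kernel. Since
$K_{j+1}-K_j\asymp K_j^{1/4}$ and $K_{j+1}-K_j\le2K_j^{1/4}$, we have
\begin{equation}\label{part}
\sum_{j\ge j_0}K_j^{-2s}m_j(k)^6\ge c\langle k\rangle^{-2s}
\quad(k\ge K_{j_0}),\qquad
\sum_jK_j^{-2s}m_j(\pm k)^2\le C\langle k\rangle^{-2s},
\end{equation}
and $\sum_jm_j^2\le C$. The constants do not depend on $j_0$. Put
\[
\varphi_j=(m_j(W)+m_j(-W))\varphi=\big((M_j+\overline M_j)V\big)(0).
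\]
By the finite speed of propagation, $\varphi_j$ is supported in $\Omega'$ for
large $j$. Moreover,
\[
A_{K_j}(\rho\varphi_j)=M_j^2(M_j+\overline M_j)V\big|_{I\times\omega}.
\]
For large $j$ the right hand side involves $V$ only on $(0,T)\times\omega$,
where $T=6R+1$. By the Plancherel theorem,
$\sum_{j\ge j_0}\|A_{K_j}(\rho\varphi_j)\|^2\le C\|V\|^2_{L^2((0,T)\times\omega)}$.
We sum \eqref{bandeq} over $j\ge j_0$ and use \eqref{part} and $m_j\ge0$:
\[
c\ell^2R\,\|1_{[K_{j_0},\infty)}(W)\varphi\|_{-s}^2-C\|\varphi\|^2_{-s}
\le C_{R,\ell}\|V\|^2_{L^2((0,T)\times\omega)} .
\]
Choose $R\ge R_0$ of order $\ell^{-2}$ so that $c\ell^2R\ge C+1$ and $T$
exceeds the diameter of $\Omega'$ in the metric $\rho\,dx^2$. Then
\begin{equation}\label{weak}
\|\varphi\|_{-s}\le C\|V\|_{L^2((0,T)\times\omega)}+C\|\varphi\|_{-s-1/4}.
\end{equation}

Suppose that \eqref{main} fails. Then there are $f_n$ with
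$\|f_n\|_{H^{-s}}=1$ whose data tend to zero. A subsequence converges in
$H^{-s-1/4}$ to some $f\in H^{-s}$ supported in $\overline\Omega$. By
\eqref{norms} and \eqref{weak}, $f\neq0$. The corresponding solution $V$ is
even in $t$ and vanishes on $(-T,T)\times\omega$. Tataru's theorem gives
$f=0$, a contradiction.
\end{proof}

\subsection{Increasing stability}

By \eqref{decay}, the limiting absorption principle \cite{Ag} applies, and
$u_f=-g(k)(W^2-k^2-i0)^{-1}\rho^{-1}f$. We measure the data of Problem
\ref{P1} in the norm
\[
\|F\|_*^2=\int_{\underline k}^{\overline k}\frac{k^2}{|g(k)|^2}
\|F(\cdot,k)\|^2_{L^2(\omega)}\,dk .
\]

\begin{theorem}[Stability for Problem \ref{P1}]\label{incr}
Let the conclusion of Theorem \ref{obs} hold for the given realization. Fix
$\Omega$, $\omega$, $\underline k>0$ and $0<\beta<r$. There exists $C$ such
that, for all $\overline k>\max(1,\underline k)$ and all real $f$ supported
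in $\overline\Omega$ with $\|f\|_{H^\beta(\R^3)}\le E$,
\begin{equation}\label{increq}
\|f\|_{L^2}\le C\Big(E^{\frac s{\beta+s}}\|u_f\|_*^{\frac\beta{\beta+s}}
+E\,\overline k^{\,-\beta}\Big).
\end{equation}
\end{theorem}

\begin{proof}
Let $\vartheta_0$ be a smooth function which vanishes on $[0,\underline k]$
and equals $1$ for large $k$. Put
\[
\mathcal N(\varphi)=\|\langle t\rangle^{-1}\cos(tW)\vartheta_0(W)\varphi
\|_{L^2(\R\times\omega)}\le C\|\varphi\|.
\]
We claim that
\begin{equation}\label{high}
\|\varphi\|_{-s}\le C\mathcal N(\varphi),\qquad\varphi\in L^2(\Omega').
\end{equation}
Theorem \ref{obs} for $\Omega'$ gives this inequality with an additional term
$C\|\varphi\|_{-s-1/4}$. We remove it by compactness, as above. For the limit
$\varphi$, Tataru's theorem gives $\vartheta_0(W)\varphi=0$. Then
$\cos(tW)\varphi$ is entire in $t$. It vanishes on a distant ball for small
$t$, and hence for all $t$. Tataru's theorem now gives $\varphi=0$, which
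proves the claim.

Let $\vartheta_1\in C_0^\infty(-1,1)$ be even and equal to $1$ near $0$. For
$1\le\kappa\le\overline k$ and $\varphi=\rho^{-1}f$ put
$\varphi^\kappa=\vartheta_1(W/\kappa)\varphi$. Since $f$ is real, Stone's
formula gives
\[
\cos(tW)\vartheta_0(W)\varphi^\kappa=-\frac2\pi
\int_{\underline k}^{\overline k}\cos(tk)\,\vartheta_0(k)\vartheta_1(k/\kappa)
\,k\operatorname{Im}\frac{u_f(\cdot,k)}{g(k)}\,dk .
\]
Hence $\mathcal N(\varphi^\kappa)\le C\|u_f\|_*$. By the finite speed of
propagation, the norm of $\varphi^\kappa$ in $L^2(\R^3\setminus\Omega')$ is at
most $C_N\kappa^{-N}E$ for all $N$. Applying \eqref{high} to
$1_{\Omega'}\varphi^\kappa$, we obtain
\[
\|\varphi\|\le C\kappa^s\|\varphi^\kappa\|_{-s}+\|\varphi-\varphi^\kappa\|
\le C\big(\kappa^s\|u_f\|_*+\kappa^{-\beta}E\big).
\]
If $\|u_f\|_*\ge E$, then \eqref{increq} is trivial. Otherwise take
$\kappa=\min\{\overline k,(E/\|u_f\|_*)^{1/(\beta+s)}\}$.
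\end{proof}

\subsection{Convergence rate}

Let $\mathcal H$ be the space of real functions in $H^\beta(\R^3)$ supported
in $\overline\Omega$. Let $f^*\in\mathcal H$ be the true source, and let the
data $F$ satisfy $\|F-u_{f^*}\|_*\le\delta$, where $\delta>0$. Consider the
Tikhonov functional
\[
J_\delta(f)=\|u_f-F\|_*^2+\delta^2\|f\|^2_{H^\beta},\qquad f\in\mathcal H .
\]

\begin{corollary}[The convergence rate]
Under the assumptions of Theorem \ref{incr}, $J_\delta$ has a unique
minimizer $f_\delta$, and
\[
\|f_\delta-f^*\|_{L^2}\le C\big(1+\|f^*\|_{H^\beta}\big)
\big(\delta^{\beta/(\beta+s)}+\overline k^{\,-\beta}\big),
\]
where $C$ does not depend on $\delta$, $\overline k$ and $f^*$.
\end{corollary}

\begin{proof}
The functional is quadratic, continuous and coercive, so it has a unique
minimizer. Let $E=2(1+\|f^*\|_{H^\beta})$. The inequality
$J_\delta(f_\delta)\le J_\delta(f^*)$ gives
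$\|f_\delta-f^*\|_{H^\beta}\le E$ and $\|u_{f_\delta-f^*}\|_*\le\delta E$. It
remains to apply \eqref{increq}.
\end{proof}

\section{Optimality of the loss of derivatives}\label{sec6}

\begin{theorem}\label{sharp}
Almost surely the following holds for all balls $\Omega,\omega$. If a
complete geodesic through a point of $\Omega$ misses $\overline\omega$, then
for every $T$ and every $s'<s$ estimate \eqref{main} fails with $s'$ in place
of $s$.
\end{theorem}

\begin{proof}
We may take $s'\ge0$ and $T$ an integer, and enlarge $\omega$ slightly so
that it is rational. Choose $x_0\in\Omega$ and $\theta\in\mathbb S^2$ from
fixed countable dense sets so that $\gamma_{x_0,\theta}(t)\notin\overline\omega$
for $|t|\le T+2$. Thus only countably many choices of parameters occur. Let
$I=(-T,T)$, $K=16^j$ and $\Lambda=K^{3/4}$. For a real nonzero
$\zeta\in C_0^\infty(\R^3)$ put
\[
f_K(x)=K^{3/4}\zeta\big(K^{1/2}(x-x_0)\big)
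\cos\big(K\rho_K(x_0)^{1/2}\,\theta\cdot x\big).
\]
This function depends only on $X^\flat$, and $\|f_K\|\asymp1$. By the Markov
inequality and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{markov}
\|\Pi'Y_Kf_K\|^2\le j^2\,\E^\sharp\|\Pi'Y_Kf_K\|^2\quad\mbox{for large }j .
\end{equation}

By Lemma \ref{prop}(a), $\mathrm{WF}(v_{f_K})$ lies on the two forward rays
which start at $x_0$ in the directions $\pm\theta$. So $Mv_{f_K}$ is
negligible on $I\times\omega$. For $t\le T+1$ these rays stay at a positive
distance from the closed set which contains all $\mathrm{WF}(w_\psi)$. Near
their base points both sets lie in $\{\tau=-1\}$, so their spatial
frequencies are separated. Hence $\widehat{\rho_K\chi B_{f_K,\psi}}$ is
negligible for $|\eta|\le cK$, uniformly for $\|\psi\|\le1$. As in Steps 2
and 3 of the proof of Theorem \ref{band}, formula \eqref{var} and Lemma
\ref{point}(a) give
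\[
\E^\sharp\|\Pi'Y_Kf_K\|^2\le CK^{-2r-3}\int\sup_\psi|B_{f_K,\psi}(x)|^2dx
+o(K^{-2s})\le CK^{-2s}.
\]
By \eqref{born}, \eqref{compress} and \eqref{markov},
$\|A_Kf_K\|\le CK^{-s}\log K$.

Let $\varphi_K=(m(W)^2+m(-W)^2)\rho^{-1}f_K$. This function is real, and it
is supported in $\Omega$ for large $K$. A direct computation gives
$\|(W^2-K^2)\rho^{-1}f_K\|=O(K^{3/2})$, so that
$\|(W-K)\rho^{-1}f_K\|=O(K^{1/2})=o(\Lambda)$. Therefore
$\varphi_K=\rho^{-1}f_K+o(1)$ and $\|\varphi_K\|_{-s'}\ge cK^{-s'}$. On the
other hand, with the real function $V_+=\cE(\delta\otimes f_K)$,
\[
\cos(tW)\varphi_K=(M^2+\overline M^2)\big(V_+(t)+V_+(-t)\big).
\]
Complex conjugation and time reversal each interchange $M$ and $\overline M$.
Hence the norm of this solution in $L^2((0,T)\times\omega)$ is at most
$4\|A_Kf_K\|=o(K^{-s'})$. By \eqref{norms}, the sources $\rho\varphi_K$
violate the estimate with the exponent $s'$.
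\end{proof}

\end{document}
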